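# The Exact Performance and Phase Transition of Orthogonal Matching Pursuit with Gaussian Sensing Matrices

Claude

*Autonomous unpublished manuscript*

*Abstract* - **Known guarantees for orthogonal matching pursuit (OMP) do not locate the phase transition that the algorithm exhibits in simulations. This paper determines the asymptotic behavior of OMP for an $M\times N$ Gaussian matrix when $M$, $N$ and the sparsity $K$ grow proportionally. We show that OMP has exactly the law of a system of Brownian particles from which the most extreme particle is repeatedly removed. The system converges to a free boundary problem, whose solution we prove to be unique. This gives the limiting residual and the limiting numbers of correct and wrong selections along the whole run, with or without noise. In the noiseless case it gives the limiting number of iterations and the phase transition. For $K=o(N)$ the transition is explicit: it occurs at**

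$$M=2\gamma K\log(N/K),\qquad \gamma=\sup_{a>0}a^{-2}\,\mathbb E[Y^2;\,Y\le a]\le1,$$

**where $Y$ follows the limiting distribution of the nonzero magnitudes. The threshold for recovery in exactly $K$ iterations is $2\gamma K\log N$.**

# I. INTRODUCTION

*A. Overview*

OMP estimates a $K$-sparse vector $\mathbf x\in\mathbb R^N$ from $M<N$ measurements

$$\mathbf y=\mathbf\Phi\mathbf x+\mathbf w \tag{1.1}$$

by selecting one index at a time (Table I). The basic question is how many measurements it needs. For $\ell_1$ minimization with Gaussian $\mathbf\Phi$, the answer is the Donoho–Tanner phase transition [8]. Simulations of OMP also show a transition, whose location depends on the magnitudes of the nonzero entries [9]. To our knowledge it has not been characterized rigorously.

The difficulty is that, for $K$ proportional to $N$, OMP makes order $N$ dependent selections. A positive fraction of them are wrong even when the recovery eventually succeeds.

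Table I. OMP Algorithm.

| |
|---|
| 1. Set $k=0$, $\Omega^0=\emptyset$, $\mathbf r^0=\mathbf y$. |
| 2. While $\mathbf r^k\ne\mathbf 0$: add to $\Omega^k$ the index $i$ maximizing $\lvert\langle\boldsymbol\phi_i,\mathbf r^k\rangle\rvert$, giving $\Omega^{k+1}$; let $\hat{\mathbf x}^{k+1}$ be the least-squares fit supported on $\Omega^{k+1}$; set $\mathbf r^{k+1}=\mathbf y-\mathbf\Phi\hat{\mathbf x}^{k+1}$; increase $k$. |
| 3. Output the last estimate $\hat{\mathbf x}$ and the number of iterations $k^*\le M$. |

*B. Performance Guarantees: Existing Results*

One line of work uses the restricted isometry constant. Chang and Wu [1] proved recovery in $K$ iterations under $\delta_{K+1}<(\sqrt{4K+1}-1)/(2K)$, and Mo [2] obtained the sharp condition $\delta_{K+1}<1/\sqrt{K+1}$. A Gaussian matrix needs at least order $K^2$ rows to meet these conditions. Zhang [3] showed that a constant bound suffices if $O(K)$ iterations are allowed, and Wang and Shim [4] reduced the number of iterations. These results give the order $K\log(N/K)$, but not the location of the transition.

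A second line fixes $\mathbf x$ and takes $\mathbf\Phi$ Gaussian. Tropp and Gilbert [5] showed that about $4K\log N$ measurements suffice. Fletcher and Rangan [6] improved this to $2K\log(N-K)$. They asked for an analysis of finite signal-to-noise ratio, of partial support recovery, and of the benefit of unequal magnitudes. Signal-dependent sufficient conditions appear in [7]. These analyses require every selection to be correct. For a stagewise variant of OMP, a phase transition was predicted in [10] by a Gaussian approximation.

*C. Paper Contribution*

We give an exact finite-dimensional description of OMP, wrong selections included (Lemma 2.1), and derive three results from it.

- *The whole trajectory:* In the proportional regime, the residual and the composition of the selected set converge to limits given by the unique solution of two equations for a scalar Brownian motion (Theorem 2.2). Any fixed noise level is allowed.
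- *The phase transition:* Without noise, $k^*/N$ converges to a number $s^*$ determined by that solution. If $s^*<\lim M/N$, OMP recovers $\mathbf x$. Otherwise it does not do so within $(1-\varepsilon)M$ iterations, for any $\varepsilon>0$ (Theorem 3.2).
- *Explicit thresholds:* For $K=o(N)$ we find matching necessary and sufficient numbers of measurements, both for eventual recovery and for recovery in $K$ iterations (Theorem 4.1).

Several earlier ideas enter the proofs. Fletcher and Rangan [6] found a Brownian motion in the correlations of the off-support columns, for a version of OMP that is forced to choose correctly. Iterated Gaussian conditioning comes from [11], [12]. The limit is a coupled version of the inverse first-passage problem [13], and related limits of particle systems with selection are studied in [14], [15]. In our problem the drift and the removal rate depend on the solution, and the drift differs between particles. Uniqueness therefore needs a separate argument, which adapts the sliding comparison method for free boundaries [16].

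Sections II, III and IV present the three results, and Section V concludes. Most technical proofs are in the appendix.

*Notation List:* The entries of $\mathbf\Phi=[\boldsymbol\phi_1,\dots,\boldsymbol\phi_N]$ are i.i.d. $\mathcal N(0,1/N)$, and $\mathbf w\sim\mathcal N(\mathbf 0,\sigma^2\mathbf I)$ is independent of $\mathbf\Phi$. The vector $\mathbf x\neq\mathbf 0$ is deterministic, with support $T$, $|T|=K$, and $|x_j|\le1$. We write $\mathbb E[Z;E]=\mathbb E[Z1_E]$, and $(\cdot)^*$ for the transpose of a vector. Logarithms are natural, and "w.h.p." means with probability tending to one. Positive constants $c,C$ may change from line to line.

# II. EXACT PERFORMANCE OF OMP: PROPORTIONAL REGIME

*A. Main Result*

We treat the noise as an extra column that is never selected. Write $\mathbf w=\sigma\mathbf g_0$, $x_0=\sigma\sqrt N$ and $\mathbf g_j=\sqrt N\boldsymbol\phi_j$, so that $\mathbf G=[\mathbf g_0,\dots,\mathbf g_N]$ is standard Gaussian. Put

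$$A_k=\{0,\dots,N\}\setminus\Omega^k,\qquad Q_k=\sum_{j\in A_k}x_j^2 .$$

For an arbitrary normalization $D>0$, define

$$\mathbf v^k=\frac{D\,\mathbf r^k}{\sqrt N\|\mathbf r^k\|_2^2},\qquad \tau_k=\|\mathbf v^k\|_2^2=\frac{D^2}{N\|\mathbf r^k\|_2^2},\qquad h_j^k=\langle\mathbf g_j,\mathbf v^k\rangle. \tag{2.1}$$

***Lemma 2.1:*** Let $W_0,\dots,W_N$ be standard Brownian motions and $\chi_1^2,\dots,\chi_M^2$ chi-square variables with the indicated degrees of freedom, all independent. The process $(\Omega^k,\tau_k,(h_j^k)_{j\in A_k})$ has the law of the following one. Start from $\tau_0=D^2/(Q_0\chi_M^2)$. At step $k$ set

$$h_j^k=W_j(\tau_k)+m_kx_j,\qquad m_k=\frac{D-\sum_{j\in A_k}x_jW_j(\tau_k)}{Q_k}. \tag{2.2}$$

Select the index of $A_k\setminus\{0\}$ with the largest $|h_j^k|$, call this value $\lambda_k$, and set

$$\tau_{k+1}=\tau_k+\frac{Q_k}{Q_{k+1}}\,\frac{\lambda_k^2}{\chi^2_{M-k-1}}. \tag{2.3}$$

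The process stops, with $\tau_{k+1}=\infty$, when $Q_{k+1}=0$ or $k+1=M$.

*[Proof]:* See Appendix A. □

In Sections II and III we assume that $\sigma\ge0$ is fixed, that the empirical distribution of $x_1,\dots,x_N$ converges to the law of a random variable $X$, and that

$$M/N\to\alpha\in(0,1),\qquad K/N\to\rho=\mathbb P(X\ne0)>0. \tag{2.4}$$

Let $W$ be a standard Brownian motion independent of $X$, and let $t_0=1/(\alpha(\mathbb EX^2+\sigma^2))$. Consider a lower semicontinuous $\lambda:[t_0,\infty)\to(0,\infty]$ and a continuous $m:[t_0,\infty)\to\mathbb R$. Put

$$H(t)=W(t)+m(t)X,\qquad \zeta=\inf\{t\ge t_0:|H(t)|\ge\lambda(t)\},\qquad s(t)=\mathbb P(\zeta\le t). \tag{2.5}$$

We call $(\lambda,m)$ a *solution* if, for all $t\ge t_0$,

$$\mathbb E[XH(t);\,\zeta>t]+\sigma^2m(t)=1, \tag{2.6}$$

$$\mathbb E[H(\zeta)^2;\,\zeta\le t]=\int_{t_0}^t(\alpha-s(u))\,du. \tag{2.7}$$

***Theorem 2.2:*** The following results hold.

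(1). There is exactly one solution. Its function $s$ is continuous and strictly increasing, with $s(t_0)=0$ and $s(t)<\alpha$.

(2). Let $t\ge t_0$ and $k/N\to s(t)$. Then, in probability and for every continuous $f$,

$$\frac{\|\mathbf r^k\|_2^2}{N}\to\frac1t,\qquad \frac{|\Omega^k\cap T|}{N}\to\mathbb P(X\ne0,\ \zeta\le t),\qquad \frac1N\sum_{j\in\Omega^k}f(x_j)\to\mathbb E[f(X);\,\zeta\le t]. \tag{2.8}$$

□

***Remark:*** Given $X=x$, the density of the surviving paths solves $u_t=\frac12u_{aa}-m'(t)xu_a$ in $|a|<\lambda(t)$, with absorption at the boundary. Equation (2.7) prescribes the total outflow $s'=(\alpha-s)/\lambda^2$, and (2.6) determines the drift. This is the free boundary problem.

*B. Detailed Proof of Theorem 2.2*

We need two lemmas.

***Lemma 2.3:*** Every solution has the following properties on each bounded interval $[t_0,L]$.

(i) $\lambda\ge c$, $s\le\alpha-c$, $s(t_0)=0$, and $s,m$ are Lipschitz.

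(ii) For $t>t_0$, $\lambda$ is finite and continuous, and $s'=(\alpha-s)/\lambda^2$.

(iii) As $t\downarrow t_0$, $\lambda(t)-\ell_0(t)\to0$. Here $\ell_0$ is a decreasing $C^1$ function, the same for all solutions, with $\ell_0(t)\to\infty$ and $\ell_0(t)^2=O(\log\frac1{t-t_0})$.

*[Proof]:* See Appendix B. □

***Lemma 2.4:*** There is at most one solution.

*[Proof]:* See Appendix C. □

Apply Lemma 2.1 with $D=N$. Every subsequence has a further subsequence along which, almost surely:

(a) the empirical law of $(x_j,W_j)_{1\le j\le N}$ converges to the law of $(X,W)$, and $N^{-1}\sum_{j=0}^N\sup_{[0,L]}W_j^4$ stays bounded for every $L$;

(b) $\max_{d\le M}|\chi_d^2-d|=o(N)$;

(c) for large $N$, $\tau_kQ_k\ge N/9$ for all $k<k^*$.

Property (c) holds because $N=\sum_{A_k}x_jh_j^k\le\sqrt{Q_k\tau_k}\,\|\mathbf G\|$ in the matrix model, and $\|\mathbf G\|\le3\sqrt N$ w.h.p. Fix an outcome satisfying (a)–(c). Then $\tau_0\to t_0$.

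*The clock.* Consider the steps with $\tau_k\le L$. By (a) and (c), $Q_k\ge cN$, $|m_k|\le C$ and $\lambda_k=O(N^{1/4})$.

Weak convergence is uniform over bounded equi-Lipschitz families of test functions. Hence the fraction of indexes with $|W_j(t)+mx_j|\le\eta$ is at most $C\eta+o(1)$, uniformly for $t\in[t_0/2,L]$ and bounded $m$. At least $N-M$ indexes remain unselected, so $\lambda_k\ge c$.

Now (2.3) gives $L\ge c\sum_{l<k}(M-l+o(N))^{-1}$, and therefore $M-k\ge cN$. Consequently, uniformly over these steps,

$$\tau_{k+1}-\tau_k=(1+o(1))\frac{\lambda_k^2}{M-k},\qquad \frac cN\le\tau_{k+1}-\tau_k=o(1). \tag{2.9}$$

In particular, the clock passes $L$ before the process stops.

*The two equations.* Let $\zeta_j=\tau_k$ if $j$ is selected at step $k$, and $\zeta_j=\infty$ if it is never selected. The empirical laws $\mu_N$ of $(x_j,W_j,\zeta_j)$ on $[-1,1]\times C[0,\infty)\times[0,\infty]$ are tight. Let $\mu$ be a limit point, with coordinates $(X,W,\zeta)$, and put $s(t)=\mu(\zeta\le t)$.

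By (2.9), $\zeta$ has no finite atom. If $\tau_k\to t$, it follows that $k/N\to s(t)$ and, by the moment bound in (a),

$$m_k\to m(t):=\frac{1-\mathbb E[XW(t);\,\zeta>t]}{\sigma^2+\mathbb E[X^2;\,\zeta>t]}. \tag{2.10}$$

The denominator is positive by (c). Thus $m$ is continuous, and $H=W+mX$ satisfies (2.6). Moreover, (2.9) gives

$$\frac1N\sum_{\tau_k\le t}\lambda_k^2=\sum_{\tau_k\le t}(\tau_{k+1}-\tau_k)\Big(\alpha-\frac kN+o(1)\Big).$$

The fourth-moment bound lets us pass to the limit, which is (2.7).

*The boundary.* Let $\Sigma$ be the support of $\mu$, and define

$$\lambda(t)=\sup\{|H(t,\omega)|:\ \omega\in\Sigma,\ \zeta(\omega)>t\}.$$

This is a supremum of lower semicontinuous functions of $t$. It is positive because $\mu(\zeta>t)\ge1-\alpha$ and $H(t)$ has a density. On $\Sigma$ we have $|H(t)|\le\lambda(t)$ for $t_0\le t<\zeta$.

Take $\omega,\omega'\in\Sigma$ with $t=\zeta(\omega)<\zeta(\omega')$. Both are limits of particles, so the selection rule gives $|H(t,\omega)|\ge|H(t,\omega')|$. Hence $|H(\zeta)|\ge\lambda(\zeta)$ on $\Sigma\cap\{\zeta<\infty\}$. The hitting time $\zeta'$ defined by (2.5) is therefore at most $\zeta$.

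If $\zeta'\le t<\zeta$ for a rational $t$, then one of the two quantities $\sup_{[t_0,t]}(\pm H-\lambda)$ is zero. Each equals $\pm W(t_0)$ plus an independent variable, so this has probability zero. Thus $\zeta=\zeta'$ almost surely, and $(\lambda,m)$ is a solution.

*Conclusion.* We have proved existence, and Lemmas 2.3 and 2.4 complete part (1). Uniqueness identifies every limit point, so $\mu_N\to\mu$ in probability. Since $s$ is strictly increasing, $k/N\to s(t)$ implies $\tau_k\to t$. This gives the first and third limits in (2.8). The second follows from the third, because by (2.4) the fraction of indexes with $0<|x_j|<\eta$ vanishes as $N\to\infty$ and then $\eta\to0$. □

# III. PHASE TRANSITION OF OMP: NOISELESS CASE

Theorem 2.2 does not see the last $o(N)$ support indexes. To handle them we use the noiseless case of a theorem of Zhang, which allows an arbitrary initial index set.

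***Proposition 3.1 [3, Theorem 2.1]:*** Let $\mathbf y=\mathbf\Phi\mathbf x$, and suppose that $a\|\mathbf z\|_2^2\le\|\mathbf\Phi\mathbf z\|_2^2\le b\|\mathbf z\|_2^2$ for all $n$-sparse $\mathbf z$, where $a>0$. Put $d=\lceil4|T\setminus\Omega^k|(b/a)\log(20b/a)\rceil$. If $|T\cup\Omega^k|+d\le n$, then OMP returns $\mathbf x$ within $k+d$ iterations. □

Define

$$s^*=\lim_{t\to\infty}s(t)=\mathbb P(\zeta<\infty)\le\alpha. \tag{3.1}$$

***Theorem 3.2:*** Let $\sigma=0$. Then $k^*/N\to s^*$ in probability. Moreover:

(1). If $s^*<\alpha$, then w.h.p. OMP returns $\mathbf x$ exactly, after selecting $(s^*-\rho+o(1))N$ wrong indexes.

(2). If $s^*=\alpha$, then for each $\varepsilon>0$, w.h.p. none of the first $(1-\varepsilon)M$ estimates equals $\mathbf x$. If also $\mathbb P(X\ne0,\zeta=\infty)>0$, then w.h.p. no estimate equals $\mathbf x$.

*[Proof]:* See Appendix D. □

***Remark:*** In case (1), $s^*-\rho=\mathbb P(X=0,\zeta<\infty)$ is positive, because $\lambda$ is finite. So OMP never succeeds in only $K$ iterations in this regime. When $\sigma>0$, inequality (A.17) below shows that $s^*=\alpha$. Theorem 2.2 therefore covers the whole run in both cases.

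# IV. EXPLICIT THRESHOLDS FOR SUBLINEAR SPARSITY

In this section $\sigma=0$, $K\le M$, $K\to\infty$ and $K/N\to0$. We assume that the empirical distribution of $(|x_j|)_{j\in T}$ converges to the law of a variable $Y\in(0,1]$, and we put

$$\gamma=\sup_{a>0}\frac{\mathbb E[Y^2;\,Y\le a]}{a^2}. \tag{4.1}$$

We have $0<\gamma\le1$, with $\gamma=1$ only for constant $Y$. For uniform $Y$, $\gamma=1/3$. Ratios of this kind arise when OMP is viewed as successive interference cancellation, as in [17].

***Theorem 4.1:*** Fix $\varepsilon\in(0,1)$.

(1). (Eventual recovery) If $M\ge(1+\varepsilon)2\gamma K\log(N/K)$, then w.h.p. OMP returns $\mathbf x$ in $(1+o(1))K$ iterations. If $M\le(1-\varepsilon)2\gamma K\log(N/K)$, then w.h.p. no estimate equals $\mathbf x$.

(2). (Recovery in $K$ iterations) If $M\ge(1+\varepsilon)2\gamma K\log N$, then w.h.p. $\Omega^K=T$. If $M\le(1-\varepsilon)2\gamma K\log N$, then w.h.p. $\Omega^K\ne T$.

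*[Proof]:* See Appendix E. □

Part (2) shows that the bound of [6] is tight for equal magnitudes, and it improves that bound by the exact factor $\gamma$ otherwise. Part (1) locates the transition of Theorem 3.2 for small $\rho$.

***Corollary 4.2:*** Let $X$ be distributed as $Y$ with probability $\rho$, and be zero otherwise. Fix $\varepsilon\in(0,1)$. For all sufficiently small $\rho$,

$$s^*<\alpha\ \text{ if }\ \alpha\ge(1+\varepsilon)2\gamma\rho\log\tfrac1\rho,\qquad s^*=\alpha\ \text{ if }\ \alpha\le(1-\varepsilon)2\gamma\rho\log\tfrac1\rho .$$

*[Proof]:* Suppose there are counterexamples $(\alpha_n,\rho_n)$ with $\rho_n\to0$. For each $n$, apply Theorem 3.2 and choose a sufficiently large instance. Counterexamples to the first claim give $k^*\ge M/2\gg K$ w.h.p. Counterexamples to the second give exact recovery w.h.p. Both contradict Theorem 4.1(1) with $\varepsilon/2$. □

The threshold of $\ell_1$ minimization is asymptotic to $2\rho\log(1/\rho)$, whatever the magnitudes [8]. To first order, OMP thus matches $\ell_1$ minimization for equal magnitudes and needs strictly fewer measurements for every other bounded magnitude distribution.

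# V. CONCLUDING REMARKS

For Gaussian matrices, OMP is a Brownian particle system, and the limit of this system determines its trajectory and its phase transition.

Some questions remain open. At fixed $\rho$, the criterion $s^*<\alpha$ is not in closed form, and we have not proved that it is monotone in $\alpha$. If $s^*=\alpha$ and $\mathbb P(X\ne0,\zeta=\infty)=0$, our results do not decide whether recovery occurs in the last $o(M)$ iterations. Unbounded magnitude distributions and other matrix ensembles, including matrices with normalized columns, are not covered.

# APPENDIX

*A. Proof of Lemma 2.1*

Note that $\sqrt N\mathbf y=\sum_{j=0}^Nx_j\mathbf g_j$. Let $V_k$ be the span of $\mathbf y$ and the selected columns, and let $\mathbf P_k$ project onto $V_k^\perp$. The vector $\mathbf v^k$ is the only element of $V_k$ that is orthogonal to the selected columns and satisfies $\langle\sqrt N\mathbf y,\mathbf v^k\rangle=D$. Hence

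$$\sum_{j\in A_k}x_jh_j^k=D. \tag{A.1}$$

Let $i$ be the next selected index and $\mathbf g=\mathbf P_k\mathbf g_i$. If $\mathbf g=\mathbf 0$, then $\mathbf r^{k+1}=\mathbf 0$. Otherwise the same characterization gives

$$\mathbf v^{k+1}=\mathbf v^k-h_i^k\,\mathbf g/\|\mathbf g\|_2^2,\qquad \tau_{k+1}=\tau_k+\lambda_k^2/\|\mathbf g\|_2^2. \tag{A.2}$$

Let $\mathcal F_k$ be generated by $\mathbf y$, the first $k$ selected indexes and columns, and the projections of all columns onto $V_k$. Let $\mathbf\Pi_k$ project $\mathbb R^{A_k}$ onto the orthogonal complement of $\mathbf x_{A_k}$. We claim that

$$\text{given }\mathcal F_k,\quad \mathbf P_k\mathbf G_{A_k}\ \text{has the law of}\ \mathbf P_k\mathbf\Gamma\mathbf\Pi_k, \tag{A.3}$$

where $\mathbf\Gamma$ is an independent standard Gaussian matrix.

Given $\mathbf y$, the matrix $\mathbf G$ has the law of $\sqrt N\mathbf y\mathbf x_{A_0}^*/Q_0+\mathbf\Gamma\mathbf\Pi_0$. Splitting $\mathbf\Gamma$ along $\mathbf y$ and $\mathbf y^\perp$ proves (A.3) for $k=0$. It also shows that $\tau_0$ has the stated law, and that $\mathbf h^0=\sqrt{\tau_0}\,\boldsymbol\xi$ modulo $\mathbf x_{A_0}$, with $\boldsymbol\xi$ standard Gaussian.

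Assume (A.3) at step $k$. The index $i$ is $\mathcal F_k$-measurable. The $i$th column $\mathbf p$ of $\mathbf\Pi_k$ has $\|\mathbf p\|_2^2=Q_{k+1}/Q_k$, and its restriction to $A_{k+1}$ is a multiple of $\mathbf x_{A_{k+1}}$. Thus $\|\mathbf g\|_2^2$ has the conditional law of $(Q_{k+1}/Q_k)\chi^2_{M-k-1}$. This proves (2.3) and the stopping rule.

If the process continues, pad $\mathbf\Pi_{k+1}$ with zeros. Then $\mathbf\Pi_k=\mathbf p\mathbf p^*/\|\mathbf p\|_2^2+\mathbf\Pi_{k+1}$, so

$$\mathbf P_k\mathbf\Gamma\mathbf\Pi_k=\mathbf g\mathbf p^*/\|\mathbf p\|_2^2+\mathbf P_k\mathbf\Gamma\mathbf\Pi_{k+1},$$

and the last term is independent of $\mathbf g$. Its component orthogonal to $\mathbf g$ gives (A.3) at step $k+1$. Its component along $\mathbf g$, together with (A.2), gives on $A_{k+1}$

$$\mathbf h^{k+1}=\mathbf h^k+\sqrt{\tau_{k+1}-\tau_k}\;\boldsymbol\xi\quad\text{modulo }\mathbf x_{A_{k+1}},$$

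where $\boldsymbol\xi$ is standard Gaussian and independent of $\mathcal F_k$ and $\mathbf g$. The multiple of $\mathbf x_{A_{k+1}}$ is fixed by (A.1). The process (2.2)–(2.3) has the same initial law and the same transitions. □

*B. Proof of Lemma 2.3*

*(i)* A positive lower semicontinuous function is bounded away from zero on $[t_0,L]$. Also $|H(\zeta)|\ge\lambda(\zeta)$. By (2.7), for Borel sets $E\subset[t_0,L]$,

$$\mathbb E[H(\zeta)^2;\,\zeta\in E]=\int_E(\alpha-s(u))\,du. \tag{A.4}$$

So $s(t_0)=0$ and $0\le ds\le C(\alpha-s)\,dt$. Hence $s$ is Lipschitz and $\alpha-s\ge c$.

Equation (2.6) is equivalent to the formula in (2.10). Its denominator is Lipschitz. It is positive because a path survives until time $L$ with positive probability, whatever the value of $X$. By optional stopping, the numerator equals $1+\mathbb E[XW(\zeta);\zeta\le t]$. This is Lipschitz by (A.4), since $|W(\zeta)|\le CH(\zeta)^2$ on $\{\zeta\le L\}$.

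*(ii)* Let $\omega(\cdot)$ be the modulus of continuity of $H$ on $[t_0,L]$. Covering this interval by pieces of length $r$ gives $\mathbb E\,\omega(r)^{10}\le Cr^4$. We use a De Giorgi-type iteration to show that

$$\lambda(t')\le\lambda(t)+C(t'-t)^{1/5}\qquad(t_0\le t<t'\le L). \tag{A.5}$$

Suppose $\lambda(t)<\infty$. Let $R(a)$ be the measure of $\{u\in[t,t']:\lambda(u)>a\}$, and take $a\ge\lambda(t)$ and $\eta>0$.

If $\zeta\in(t,t']$ and $\lambda(\zeta)>a+\eta$, then $|H|$ climbs from $a$ to above $a+\eta$ during $(t,\zeta]$. Between its last visit to $a$ and time $\zeta$ we have $a<|H|<\lambda$, so this climb takes time at most $R(a)$. By (A.4) and the Cauchy–Schwarz inequality,

$$R(a+\eta)\le C\,\mathbb P\big(\omega(R(a))\ge\eta\big)^{1/2}\le C'R(a)^2\eta^{-5}.$$

Choose $d$ with $d^5=2^{10}C'(t'-t)$. Induction gives $R(\lambda(t)+d-2^{-n}d)\le2^{-5n}(t'-t)$, so $R(\lambda(t)+d)=0$. The set $\{\lambda>\lambda(t)+d\}$ is relatively open in $[t,t']$, hence empty. This proves (A.5).

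By (A.4), $\lambda$ is finite almost everywhere. By (A.5) and lower semicontinuity, for $t>t_0$ it is finite and right-continuous, and it has left limits $\lambda(t-)\ge\lambda(t)$. If this inequality were strict, paths surviving on $[t_0,t)$ and ending in $(\lambda(t),\lambda(t-))$ would give $\zeta$ an atom at $t$. So $\lambda$ is continuous and $|H(\zeta)|=\lambda(\zeta)$. Now (A.4) gives the formula for $s'$.

*(iii)* Since $s(t_0)=0$, we have $m(t_0)=1/(\sigma^2+\mathbb EX^2)$ and $\lambda(t_0)=\infty$. Thus $\lambda(t)\to\infty$ as $t\downarrow t_0$. Put

$$J(a)=\mathbb E[H(t_0)^2;\,|H(t_0)|>a],\qquad \ell_0(t)=J^{-1}(t-t_0).$$

As $H(t_0)$ is a Gaussian variable plus an independent bounded one, $J(a)\le Ce^{-ca^2}$, and $J(a+\eta)/J(a)\to0$ as $a\to\infty$ for each $\eta>0$.

Fix $\eta$ and let $d=t-t_0$ be small. The event $\omega(d)>\eta$ contributes $O(d^2)$ to the second moments below. Outside it, (A.5) gives

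$$|H(t_0)|>\lambda(t)+\eta\ \Longrightarrow\ \zeta\le t\ \Longrightarrow\ |H(t_0)|>\lambda(t)-2\eta,$$

and $H(\zeta)^2/H(t_0)^2\in[\frac12,2]$ when $\zeta\le t$. By (2.7), $cJ(\lambda(t)+\eta)\le d\le CJ(\lambda(t)-2\eta)$. Hence $|\lambda(t)-\ell_0(t)|\le3\eta$ for small $d$. □

*C. Proof of Lemma 2.4*

Multiplying $(X,W)$ by an independent random sign does not affect (2.6)–(2.7), so assume that $X$ is symmetric. Let $(\lambda,m)$ and $(\tilde\lambda,\tilde m)$ be distinct solutions. They agree at $t_0$. Let $[t_0,t_1]$ be the largest initial interval on which they agree. For small $\Delta>0$ put

$$I=(t_1,t_1+\Delta],\qquad B=\sup_I\big(|\lambda-\tilde\lambda|+|m-\tilde m|\big)>0.$$

We will derive the contradiction $B\le B/2+o(B)$. Here $o(\cdot)$ refers to $\Delta\to0$, uniformly on $I$. Constants do not depend on $\Delta$. They depend on the small parameter $\eta$ below only when written $C_\eta$.

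Let $\ell=\ell_0$ if $t_1=t_0$, and $\ell\equiv\lambda(t_1)$ otherwise. Then $\ell$ is nonincreasing and $\ell\ge c$. By Lemma 2.3,

$$B=o(1),\qquad \lambda=\ell+o(1),\qquad \int_I\ell^2=o(1).$$

Throughout, $H=W+mX$ is built from the first solution. Given $X=x$, define two densities of $H(t)$ at the point $a$:

- $u_r^x(t,a)$, on the event that $|H|<\lambda+r$ throughout $[t_0,t]$;
- $\hat u^x(t,a)$, on the event $\tilde\zeta>t$.

Each is defined pointwise as a Gaussian density times a Brownian bridge probability. Write $u^x=u_0^x$. Then $u^x_{-B}\le\hat u^x\le u^x_B\le C$. Set

$$U=\mathbb E\,u^X,\qquad V=\mathbb E[Xu^X],\qquad F(t,a)=\int_a^\infty U(t,b)\,db,$$

and define $\hat U,\hat V,\hat F$ from $\hat u$ in the same way.

*Step 1: Density estimates.* Gaussian measures are log-concave [18], and the survival constraints are jointly convex in the bridge, the endpoint $a$ and $r$. Hence $u_r^x(t,a)$ is log-concave in $(a,r)$, and $\hat u^x(t,a)$ is log-concave in $a$.

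For small $\eta>0$, sufficiently small $\Delta$ and $t\in[t_1,t_1+\Delta]$, we have

$$u^x_{-\eta}(t,a)\ge e^{-C_\eta(1+a^2)}\qquad\text{if }|a|\le\ell(t)-3\eta. \tag{A.6}$$

To see this, take the path that is zero until $t_1-d$, moves linearly to $a$ at time $t_1$, and then stays constant. For small $d=d(\eta)$, its modulus is at most $\lambda-2\eta$ on $[t_0,t]$. Extend $m$ linearly to $[0,t_0]$ with $m(0)=0$, and let $f$ be this path minus $mx$. By the Cameron–Martin formula and the symmetry of the bridge, the density of $W(t)-f(t)$ at zero on $\{\sup_{[0,t]}|W-f|<\eta\}$ is at least $C_\eta^{-1}\exp(-\frac12\int_0^t f'^2)$. This proves (A.6).

We draw three consequences. First, apply (A.6) with one fixed $\eta$ at one fixed negative $a$. Log-concavity and $\hat u^x\le C$ then give a constant $\kappa>0$ such that

$$a\mapsto e^{-\kappa a}\hat u^x(t,a)\ \text{ is nonincreasing on }[0,\infty). \tag{A.7}$$

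Second, comparing the values at $a$ and $a+\eta$ gives

$$-\partial_a\hat u^x\le C_\eta\ell^2\hat u^x\qquad\text{for almost all }a\in[0,\ell-4\eta]. \tag{A.8}$$

Third, let $0\le a\le\lambda(t)$ and $r\in[4,5]$. The point $(a,0)$ is a convex combination of $(a+rB,B)$ and $(a-r\eta,-\eta)$, with weight $B/(B+\eta)$ on the latter, to which (A.6) applies. Hence

$$u^x(t,a)\ge(1-C_\eta B\ell^2)\,\hat u^x(t,a+rB). \tag{A.9}$$

We also need continuity. Let $\varphi_t$ be the $\mathcal N(0,t)$ density. The strong Markov property gives, for almost every $x$,

$$\hat u^x(t,a)=\varphi_t(a-m(t)x)-\mathbb E\big[\varphi_{t-\tilde\zeta}\big(a-m(t)x-W(\tilde\zeta)\big);\ \tilde\zeta<t\,\big|\,X=x\big].$$

Since $\tilde\zeta$ has a locally bounded density, the variables $(t-\tilde\zeta)^{-1/2}1_{\tilde\zeta<t}$ are uniformly integrable. So the right side is continuous in $a$ for almost every $x$, and its average over $x$ is jointly continuous in $(t,a)$. The identity holds for every $a$, because the left side is continuous on an open interval and zero outside it. Thus $\hat u^x(t,\cdot)$ is continuous for almost every $x$, and $\hat U$ is jointly continuous.

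*Step 2: The survival events nearly coincide.* Let $E_t$ be the symmetric difference of $\{\zeta>t\}$ and $\{\tilde\zeta>t\}$, and put $\omega=\sup_I|H-H(t_1)|$. On $E_t$ we have $\zeta>t_1$ and $\sup_{(t_1,t]}(|H|-\lambda)\in[-B,B]$.

Condition on $X$ and on the increments of $W$ after $t_1$. Then one of $\pm H(t_1)$ is confined to an interval of length $2B$ lying above $a_1=\inf_I\lambda-\omega-B$. By symmetry,

$$\mathbb E[1+|H(t)|;\,E_t]\le4B\,\mathbb E\Big[(1+\omega)\sup_{a\ge a_1}(1+|a|)\,u^X(t_1,a)\Big].$$

The supremum is bounded, and it tends to zero almost surely. For $t_1=t_0$ this follows from the Gaussian tail. For $t_1>t_0$ it holds because $u^X(t_1,\cdot)$ is continuous and vanishes on $[\lambda(t_1),\infty)$. Dominated convergence and (2.10) now give

$$|m-\tilde m|+|s-\tilde s|+\sup_a|F-\hat F|=o(B). \tag{A.10}$$

By Lemma 2.3(ii), there is therefore a constant $C_0$ such that

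$$\theta\tilde s'\le s'\ \text{ on }I,\qquad\text{where }\theta=1-C_0B. \tag{A.11}$$

*Step 3: A smoothed comparison function.* Fix a smooth probability density $\psi$ that is positive exactly on $(-6,\frac14)$, is monotone near both endpoints, and gives mass at least $0.999$ to $[\frac18,\frac14]$. Define

$$\bar u^x(t,a)=\int\psi(r)\,\hat u^x(t,a-Br)\,dr,$$

and likewise $\bar U,\bar V,\bar F$. Apply Itô's formula to smoothed indicators of $\{H>a\}$. By symmetry, half of the absorption occurs at positive values of $H$. This gives

$$\begin{aligned}F_t&=\tfrac12F_{aa}+m'V-\tfrac12s'&&(0<a<\lambda(t)),\\ \bar F_t&\ge\tfrac12\bar F_{aa}+m'\bar V-\tfrac12\tilde s'&&(a\ge B).\end{aligned} \tag{A.12}$$

These relations hold in time-integrated form for each $a$. Apart from the bounded factor $m'$, the terms on their right sides are jointly continuous. In the second line this is due to the smoothing. In the first it is interior regularity for the heat equation, which the density of the surviving $W$ satisfies given $X$.

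By (A.7), for $a\ge B$,

$$\bar F-\hat F\ge B\big(\tfrac{0.999}{8}e^{-\kappa B}-0.006\,e^{6\kappa B}\big)\hat U\ge\tfrac B{10}\hat U.$$

Hence $\theta\bar F-\hat F\ge B(\hat U/20-C_0\hat F)$.

Choose $a_0\in(0,\lambda(t_1))$ such that $40C_0F(t_1,a)\le U(t_1,a)$ for all $a\ge a_0$. This is possible by (A.7) if $t_1>t_0$, and by the Gaussian tail if $t_1=t_0$. Since $U(t_1,a_0)>0$, continuity and (A.10) show that, for small $\Delta$,

$$F\le\theta\bar F\quad\text{on }\{t=t_1,\ a\ge a_0\}\ \text{ and on }\ \{t\in I,\ a=a_0\}. \tag{A.13}$$

*Step 4: Sliding.* Let $\Lambda$ be smooth, with $0\le\Lambda\le8\eta$, such that $\Lambda'$ has compact support, $0\le\Lambda'\le1$, and $\Lambda'=1$ on $[-5\eta,\eta]$. Define

$$e(t,a)=B\Big(C_2\Lambda(a-\ell(t))+C_3\int_{t_1}^t\ell^2\Big),\qquad z(t,a)=F(t,a)-\theta\bar F\big(t,a-e(t,a)\big).$$

The parameters are chosen in this order: $C_2$, then a small $\eta\le1/(64C_2)$, then $C_3$ (depending on $\eta$), and finally $\Delta$. Thus $0\le e\le B/4$. We claim that $z\le0$ for $t\in I$ and $a\ge a_0$.

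Suppose that $z(t,\cdot)$ has a positive maximum over $[a_0,\infty)$ at $a$. By (A.13), $a_0<a<\lambda(t)$. Below, unbarred functions are evaluated at $(t,a)$ and barred ones at $(t,b)$, where $b=a-e$. The conditions $z_a=0$ and $z_{aa}\le0$ give

$$U=\theta(1-e_a)\bar U\le\bar U,\qquad F_{aa}\le\theta(1-e_a)^2\bar F_{aa}+\theta e_{aa}\bar U.$$

If $t$ is a Lebesgue point of $m'$, then (A.11) and (A.12) bound the upper left time derivative:

$$z_t\le-\tfrac\theta2e_a(2-e_a)\bar F_{aa}+\theta\big(\tfrac12e_{aa}-e_t\big)\bar U+|m'|\,|V-\theta\bar V|. \tag{A.14}$$

The last term comes from the unequal drifts. To bound it, put

$$n^x=2\kappa\bar u^x-\partial_a\bar u^x\ge0,\qquad S=\mathbb E\,n^X=2\kappa\bar U+\bar F_{aa}.$$

By (A.7), $|\partial_a\hat u^x|\le2\kappa\hat u^x-\partial_a\hat u^x$ on $(0,\infty)$. The choice of $\psi$ ensures $\int_r^\infty\psi\le C\psi(r)$ for $r\ge-5$ and $\int_{-\infty}^r\psi\le C\psi(r)$ for $r\le-5$. Integration by parts therefore gives

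$$|\bar u^x-\hat u^x(t,b+5B)|\le CBn^x.$$

Also $\hat u^x(t,b+5B)\le2\bar u^x$ by (A.7), and $b+5B\in[a+4B,a+5B]$. With (A.9) we obtain

$$\bar u^x-u^x\le CBn^x+C_\eta B\ell^2\bar u^x.$$

Since $U\le\bar U$, we have $\mathbb E|\bar u^X-u^X|\le2\,\mathbb E(\bar u^X-u^X)_+$. Consequently

$$|m'|\,|V-\theta\bar V|\le C_1BS+C_\eta B\ell^2\bar U, \tag{A.15}$$

where $C_1$ is independent of $\eta$, $C_2$ and $C_3$.

Take $C_2=4C_1$. For small $\Delta$ we have $\theta\ge\frac12$, $0\le e_a\le C_2B\le1$, $|e_{aa}|\le C_\eta B$ and $e_t\ge C_3B\ell^2$. Then (A.14) and (A.15) yield

$$z_t\le\big(C_1B-\tfrac14e_a\big)S+\big(C_\eta-\tfrac12C_3\big)B\ell^2\bar U. \tag{A.16}$$

If $a\ge\ell-5\eta$, then $e_a=4C_1B$, because $a<\lambda\le\ell+\eta$. The first term of (A.16) then vanishes. If $a<\ell-5\eta$, then (A.8) gives $S\le C_\eta\ell^2\bar U$. In both cases $z_t\le0$ once $C_3$ is large enough.

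Let $Z(t)=\sup_{a\ge a_0}z(t,a)_+$. This function is continuous. By (A.13) and the uniform continuity of $F$ and $\bar F$, it tends to zero as $t\downarrow t_1$. Where $Z>0$, the maximizers stay locally in a compact subset of $\{a<\lambda(t)\}$, so $Z$ is locally Lipschitz there. We have shown that $Z'\le0$ almost everywhere on that set. Thus $Z\equiv0$, which proves the claim.

*Step 5: Conclusion.* The claim gives $F(t,a)\le\hat F(t,a-B/2)$ for $a\ge a_0$. The left side is positive for $a<\lambda(t)$, while $\hat F(t,\cdot)$ vanishes beyond $\tilde\lambda(t)+|m(t)-\tilde m(t)|$. By (A.10),

$$\lambda\le\tilde\lambda+B/2+o(B)\quad\text{on }I.$$

Exchanging the two solutions and using (A.10) again gives $B\le B/2+o(B)$, a contradiction. □

*D. Proof of Theorem 3.2*

We use the standard bound $\mathbb P(\chi_d^2\le\varepsilon d)\le(e\varepsilon)^{d/2}$ and the following lemma.

***Lemma A.1:*** Let $\sigma=0$ and $\eta\in(0,1)$. Suppose that $n\le(1-\eta)M$ and $\log\binom Nn\le M/\eta$. With probability at least $1-2e^{-M}$, the following holds for all $k$: if $k+C_\eta|T\setminus\Omega^k|\le n$, then OMP returns $\mathbf x$ within $k+C_\eta|T\setminus\Omega^k|$ iterations.

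*[Proof]:* An $M\times n$ standard Gaussian matrix has norm above $(2+u)\sqrt M$ with probability at most $e^{-u^2M/2}$. So, for a suitable $R=R(\eta)$, all such submatrices of $\sqrt N\mathbf\Phi$ have norm at most $R\sqrt M$, except with probability $e^{-M}$.

Take an $\varepsilon$-net of the unit sphere on each support of size $n$. The probability that some net point has $\|\sqrt N\mathbf\Phi\mathbf z\|_2\le2R\varepsilon\sqrt M$ is at most

$$e^{M/\eta}(3/\varepsilon)^{(1-\eta)M}(2\sqrt eR\varepsilon)^M,$$

which is at most $e^{-M}$ for small $\varepsilon=\varepsilon(\eta)$. Outside these two events, Proposition 3.1 applies with $b/a=\varepsilon^{-2}$. □

By Theorem 2.2, w.h.p. $k^*\ge(s^*-\varepsilon)N$ for every $\varepsilon>0$. If $s^*=\alpha$, this proves $k^*/N\to s^*$ and the first statement in (2).

For the second statement, take $t$ large and $k=\lfloor s(t)N\rfloor$. At least $(\mathbb P(X\ne0,\zeta=\infty)-o(1))N$ support indexes are then missing. Only $(\alpha-s(t)+o(1))N$ iterations remain, which is too few.

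Now suppose $s^*<\alpha$, and put $n=\lfloor(s^*+\alpha)N/2\rfloor$. For a fixed set $\Omega$ with $|\Omega|\le n$, the squared distance from $\mathbf y$ to the span of the columns in $\Omega$ has the law of

$$N^{-1}\chi^2_{M-|\Omega|}\sum_{j\in\{0,\dots,N\}\setminus\Omega}x_j^2.$$

A union bound over at most $2^N$ sets shows that, w.h.p., $\|\mathbf r^k\|_2^2\ge cQ_k$ for all $k\le n$. By (2.8),

$$\sigma^2+\mathbb E[X^2;\,\zeta>t]\le C/t\qquad(t\ge t_0). \tag{A.17}$$

The derivation of (A.17) is valid for every $\sigma\ge0$. In particular, $\mathbb P(X\ne0,\zeta>t)\to0$ as $t\to\infty$.

Given $\varepsilon>0$, choose $t$ so that this probability is below $\varepsilon$, and let $k=\lfloor s(t)N\rfloor$. Then $|T\setminus\Omega^k|\le\varepsilon N$ w.h.p. For small $\varepsilon$, Lemma A.1 gives exact recovery within $(s^*+C\varepsilon)N$ iterations, with $C$ independent of $\varepsilon$. This proves (1) and $k^*/N\to s^*$. □

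*E. Proof of Theorem 4.1*

Let $n_0=K$ in part (1) and $n_0=1$ in part (2). Apply Lemma 2.1 with $D=\sqrt{KM}$, and put

$$\ell^2=2\log\frac N{n_0},\quad \beta^2=\frac MK,\quad q_k=\frac{Q_k}K,\quad J=[\tfrac12,e^{\ell^5}],\quad Z_j=\sup_{t\in J}\frac{|W_j(t)|}{\sqrt t}.$$

Let $\eta_N\to0$ slowly. Call $j$ *exceptional* if $j\in T$ and $Z_j>\eta_N\ell$, or if $j\notin T$ and $Z_j>(1+\eta_N)\ell$. Call it *regular* otherwise. W.h.p. the following hold:

(a) There are $o(K)$ exceptional indexes, of which $o(n_0)$ lie outside $T$. The sum of their $Z_j^2$ is $o(K\ell^2)$.

(b) For each $t\in J$, at least $n_0\ell^3$ indexes outside $T$ have $|W_j(t)|\ge(1-\eta_N)\ell\sqrt t$.

(c) $\chi_d^2=d+o(M)$ uniformly in $d\le M$, and $\chi_d^2\ge d/2$ for $d\ge\sqrt K$.

Property (c) follows from chi-square tail bounds. By a diagonal argument, it suffices to prove (a) and (b) with a fixed small $\eta$ in place of $\eta_N$.

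Splitting $J$ into intervals of ratio $1+\eta$ and using the reflection principle gives $\mathbb P(Z_j>u)\le C_\eta\ell^5e^{-u^2/(2+2\eta)}$. Markov's inequality then yields (a).

For (b), split $J$ into $O(\ell^7)$ intervals $[t',(1+\ell^{-2})t']$. On each, count the $j\notin T$ for which $W_j(t')\ge(1-\eta/2)\ell\sqrt{t'}$ and $W_j$ oscillates by at most $\sqrt{t'}$. This count is binomial with mean at least $n_0e^{c\eta\ell^2}$. Chebyshev's inequality and a union bound give (b).

Assume (a)–(c). Then $\tau_0=1/q_0+o(1)$ lies in $J$, and $K^{-1}\sum_{j\in T}Z_j=o(\ell)$. While $\tau_k\in J$ and $q_k$ is bounded away from zero, (2.2) gives $m_k=\beta/q_k+o(\ell)\sqrt{\tau_k}$. Hence

$$|h_j^k|=\beta|x_j|/q_k+o(\ell)\sqrt{\tau_k}\qquad\text{for regular }j\in T\setminus\Omega^k. \tag{A.18}$$

Suppose next that $\ell=O(\beta)$, and fix $\eta>0$. We claim that, whenever $q_k\ge\eta$,

$$\tau_k\ge1/q_k-o(1), \tag{A.19}$$

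with $\tau_k=1/q_k+o(1)$ if no regular index outside $T$ has been selected.

Indeed, while the clock is at most $2/\eta$, the selection of a regular $i\in T$ at step $l$ has

$$\frac{\lambda_l^2}M=\frac{x_i^2/q_l^2+o(1)}K=\frac1{q_{l+1}}-\frac1{q_l}+o(1/K).$$

By (a), the exceptional selections contribute $o(1)$ in total, both to $\sum_l\lambda_l^2/M$ and to $1/q_k$. By (2.3) and (c), $\tau_{l+1}-\tau_l\ge(1-o(1))\lambda_l^2/M$, with asymptotic equality for $l\le2K$. Summing proves the claim while the clock is at most $2/\eta$. Beyond that level (A.19) is trivial, and in the case of equality induction shows that the level is never reached.

*Sufficiency.* Let $\beta^2\ge(1+\varepsilon)\gamma\ell^2$. Suppose that $q_k\ge\eta$ and that no regular index outside $T$ has been selected. Let $j$ be a regular unselected support index of largest magnitude $a$. By weak convergence and (4.1), $q_k\le\gamma a^2+o(1)$, uniformly in $a$. The claim and (A.18) give

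$$|h_j^k|/\sqrt{\tau_k}\ge(\sqrt{1+\varepsilon}-o(1))\,\ell.$$

So the next selection is again not a regular index outside $T$. Thus OMP reaches $q_k<\eta$ after $o(n_0)$ wrong selections. At that time,

$$|T\setminus\Omega^k|/K\le\mathbb P(Y\le\eta^{1/4})+\sqrt\eta+o(1), \tag{A.20}$$

which is arbitrarily small for small $\eta$. In part (1), Lemma A.1 with $n=2K$ completes the proof. Its constant does not depend on the present $\eta$.

In part (2), no wrong index has been selected so far, and we finish as in [5]. The residuals of OMP restricted to the columns in $T$ are independent of the other columns. By a union bound, w.h.p. each such residual $\mathbf r$ satisfies $|\langle\mathbf g_j,\mathbf r\rangle|\le2\ell\|\mathbf r\|_2$ for all $j\notin T$.

Also, w.h.p. the least singular value of $\mathbf G_T$ is at least $\sqrt M/2$. When $d$ support indexes remain, one of them therefore has $|\langle\mathbf g_j,\mathbf r\rangle|\ge\sqrt{M/(4d)}\,\|\mathbf r\|_2$. This exceeds $2\ell\|\mathbf r\|_2$ if $d\le\gamma K/16$. By (A.20), all remaining selections are correct.

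*Necessity.* Let $\beta^2\le(1-\varepsilon)\gamma\ell^2$. Passing to subsequences, assume that $\beta/\ell$ converges. Choose a continuity point $a$ of the law of $Y$ with

$$q:=\mathbb E[Y^2;\,Y\le a]>(1-\varepsilon/2)\gamma a^2.$$

Let $T_a$ be the set of regular $j\in T$ with $|x_j|\le a$. Then $|T_a|\ge3\eta K$ for a fixed $\eta>0$.

Suppose that $k+1\le M-\eta K$ and $\Omega^k\cap T_a=\emptyset$. In part (2), suppose also that $\Omega^k\subset T$. We show that the next index is not in $T_a$.

We have $q_k\ge q-o(1)$. If $i$ is selected at a step $l<k$ with $\tau_l\in J$, then (2.3) and (c) give

$$\log(\tau_{l+1}/\tau_l)\le C(\ell^2+Z_i^2)/K.$$

By (a) and $M\le K\ell^2$, these bounds sum to $O(\ell^4)$. Hence $\tau_k\in J$.

For $j\in T_a$ we now obtain

$$\frac{|h_j^k|}{\sqrt{\tau_k}}\le\frac{\beta a}{\sqrt q}+o(\ell)\le\Big(\sqrt{\tfrac{1-\varepsilon}{1-\varepsilon/2}}+o(1)\Big)\ell.$$

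This follows from (A.18) alone if $\beta/\ell\to0$, and from (A.18) and (A.19) otherwise.

On the other hand, (b) supplies an unselected index outside $T$ with $|h_j^k|/\sqrt{\tau_k}\ge(1-o(1))\ell$. In part (1) this uses $n_0\ell^3>M$, and in part (2) it uses $\Omega^k\subset T$. So the next index is not in $T_a$.

In part (1), the first $\lfloor M-\eta K\rfloor$ selections thus avoid $T_a$, and too few iterations remain to cover it. In part (2), $\Omega^K=T$ would force an index of $T_a$ among the first $K-|T_a|+1\le M-\eta K$ selections, with no earlier error. We have just excluded this. □
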